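\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Hess}{Hess}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\bv}{\mathbf v}

\begin{document}

\title[Fundamental gaps in positive curvature]{Vanishing and Stability of the Fundamental Gap in Positive Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{58J50, 53C20, 35P15}

\begin{abstract}
We show that positive sectional curvature does not imply a lower bound of the form $c/D^2$ for the Dirichlet fundamental gap of convex domains of diameter $D$. In every dimension $n\ge3$, an explicit convex hypersurface of revolution contains convex domains with exponentially small gap. For $n\ge 6$ one can take the paraboloid. Arbitrarily small normalized gaps also occur for positively curved metrics which are $W^{2,p}$-close to the round sphere. In contrast, we prove the sharp estimate $\lambda_2-\lambda_1>3\pi^2/D^2$ for all convex domains in manifolds whose curvature is sufficiently pinched, with no assumption on the derivatives of the curvature. This answers a question of Khan, Nguyen, Tuerkoen and Wei.

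\bigskip
\noindent\textbf{Keywords.} fundamental gap, positive curvature, convex domains, pinching
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\ne M$ be a bounded domain in a complete Riemannian manifold $M^n$, and let $0<\lambda_1<\lambda_2\le\cdots$ be the eigenvalues of the problem
\[
-\Delta u=\lambda u\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega .
\]
The fundamental gap of $\Omega$ is $\Gamma(\Omega)=\lambda_2-\lambda_1$. We call $\Omega$ \emph{convex} if any two of its points are joined by a minimizing geodesic of $M$ which lies in $\Omega$. It is \emph{strongly convex} if, in addition, there is no other minimizing geodesic of $M$ between them. Convex domains of diameter $D$ in $\R^n$ and $\Sp^n$ satisfy
\begin{equation}\label{eq:FG}
\Gamma(\Omega)\ge\frac{3\pi^2}{D^2}.
\end{equation}
Following Khan, Nguyen, Tuerkoen and Wei \cite{KNTW}, we say that $M$ has the property $\Gamma_\delta$ if $\Gamma(\Omega)D^2\ge\delta\pi^2$ for all of its convex domains. One plane of negative curvature is enough to destroy $\Gamma_\delta$ for every $\delta>0$ \cite{KN}. The basic problem is then whether positive curvature implies \eqref{eq:FG}, or at least some $\Gamma_\delta$. Our main result is that it does not.

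\begin{theorem}\label{thm:graph}
Let $M^n\subset\R^{n+1}$ be the graph of $(1+|y|^2)^{p/2}$, $y\in\R^n$, where either $n\ge3$ and $p=\frac43$, or $n\ge6$ and $p=2$. Then $M$ is complete, has positive sectional curvature, and contains strongly convex domains $\Omega_j$ with diameters $D_j\to\infty$ and
\[
\Gamma(\Omega_j)\le\exp\big(-c\,D_j^{1-1/p}\big),\qquad c>0.
\]
In particular, $M$ does not satisfy $\Gamma_\delta$ for any $\delta>0$.
\end{theorem}

The normalized gap $\Gamma D^2$ also degenerates along families of closed manifolds, such as long ellipsoids (Example \ref{ex:ellipsoid}). It does so even near the round metric $g_0$.

\begin{theorem}\label{thm:near}
Let $n\ge3$, $1\le p<\infty$ and $\varepsilon>0$. There is a smooth metric $g$ on $\Sp^n$ with positive sectional curvature and $\|g-g_0\|_{W^{2,p}}<\varepsilon$, which has a strongly convex domain with $\Gamma(\Omega)D^2<\varepsilon$.
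\end{theorem}

In both theorems the curvature operator is positive, and the domains can be taken to have smooth, strictly convex boundary. The next result shows that Theorem \ref{thm:near} fails for $p=\infty$.

\begin{theorem}\label{thm:pinch}
For every $n\ge2$ there is $\eta(n)>0$ with the following property. If $M^n$ is complete and $1\le\sec\le1+\eta(n)$, then every convex domain in $M$ satisfies
\[
\lambda_2-\lambda_1>\frac{3\pi^2}{D^2}.
\]
\end{theorem}

The constant $3\pi^2$ is optimal on every such manifold, since small domains are almost Euclidean. Our proof does not give an explicit value of $\eta(n)$.

Question 1 of \cite{KNTW} asks in which topology $\Gamma_\delta$ is stable, and in particular whether $C^2$-small deformations of a round sphere satisfy $\Gamma_{2.99}$. The last two theorems give the following answer.

\begin{cor}
For $n\ge2$, the property $\Gamma_3$ holds on a $C^2$-neighborhood of the round metric on $\Sp^n$. For $n\ge3$, no property $\Gamma_\delta$ holds on a $W^{2,p}$- or $C^{1,\alpha}$-neighborhood ($p<\infty$, $\alpha<1$), even among metrics of positive curvature.
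\end{cor}

Question 2 of \cite{KNTW} asks whether $\Gamma_\delta$ passes to Gromov--Hausdorff limits. Example \ref{ex:GH} shows that it does not when the sequence collapses.

\subsection{Earlier work on the fundamental gap}

Brascamp and Lieb \cite{BL} proved that the first eigenfunction of a convex Euclidean domain is log-concave, and Singer, Wong, Yau and Yau \cite{SWYY} used this to bound the gap from below. The sharp bound \eqref{eq:FG} in $\R^n$, known as the fundamental gap conjecture, is due to Andrews and Clutterbuck \cite{AC}. On $\Sp^n$, log-concavity was proved by Lee and Wang \cite{LW}, and \eqref{eq:FG} in \cite{SWW,HW,DSW}. Convex domains with arbitrarily small normalized gap were found in hyperbolic space in \cite{BCN}, and in every manifold with some negative curvature by Khan and Nguyen \cite{KN}.

Less is known when the curvature is positive and not constant. The paper \cite{KNTW} proves $\Gamma_1$ for surfaces satisfying a fourth-order condition on the metric, which holds $C^4$-close to $\Sp^2$. Khan, Tuerkoen and Wei \cite{KTW} obtained $\Gamma\ge3\pi^2/D^2-(12+3\pi)(\kappa_{\max}-\kappa_{\min})$ on surfaces, assuming bounds on two derivatives of the curvature $\kappa$ and $D\le\pi/(2\sqrt{\kappa_{\max}})$. In higher dimensions there are estimates under stronger convexity assumptions, on conformally flat manifolds \cite{KT} and on complex projective spaces \cite{Xia,Cho}.

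\subsection{Overview of the paper}

Section \ref{sec:prelim} collects facts about convex domains, together with a criterion for a small gap. In Section \ref{sec:examples} we prove Theorems \ref{thm:graph} and \ref{thm:near}. As in \cite{BCN,KN}, the first eigenfunction concentrates in two wells, and we borrow from \cite{KN} the idea of sliding the domain until the wells balance. In those papers the barrier between the wells comes from the divergence of geodesics. Here it comes from the intrinsic curvature of the cross-sections, which is why we need $n\ge3$.

In Section \ref{sec:barrier} we prove the sharp estimate for thin domains, allowing $\nabla\Rm$ to blow up at the boundary. We use the barrier method of \cite{SWYY,LW,KNTW} and the two-point method of \cite{AC,SWW,DSW,KTW}. We do not prove log-concavity. Instead we permit an unbounded error, measured by a single barrier which also controls the effect of that error on the gap. Barriers containing $\log u$ appear in \cite{KST}, where log-concavity is assumed, and as a boundary penalty in \cite{Cho}. In Section \ref{sec:deform} we remove the assumption on $\nabla\Rm$ by Ricci flow and prove Theorem \ref{thm:pinch}.

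\section{Convex domains and necks}\label{sec:prelim}

In this section $M$ has positive curvature. A connected domain is \emph{locally convex} if its intersection with every sufficiently small ball is convex or empty. This includes convex domains, and connected domains cut out locally by smooth strictly convex hypersurfaces. Any two points of such a domain are joined by a geodesic which is shortest among curves in $\Omega$. We let $D$ be the diameter for this distance, which is the usual diameter if $\Omega$ is convex. Throughout the paper,
\[
\rho=\operatorname{dist}(\,\cdot\,,M\setminus\Omega),\qquad r=\max\rho,\qquad m=n-1 .
\]

If $\sec\ge\kappa>0$ on $\Omega$, then $\Hess\rho\le-\kappa\rho\,(g-d\rho^2)$ in $\Omega$ in the sense of upper support functions \cite{CG,AB}. Thus $\rho$ is concave and superharmonic, and $\log\rho$ is strictly concave. Testing $\Delta\rho\le0$ against $f^2/\rho$ gives Hardy's inequality
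\begin{equation}\label{eq:hardy}
\int_\Omega f^2\rho^{-2}\le4\int_\Omega|\nabla f|^2,\qquad f\in H^1_0(\Omega).
\end{equation}

\begin{lemma}\label{lem:cont}
Let $g_j\to g$ uniformly, where the $g_j$ have positive curvature, and let $\Omega_j$ be locally convex for $g_j$ and contained in a fixed compact set. Suppose that $\rho_j\to\rho$ uniformly and that $\Omega=\{\rho>0\}$ is nonempty and connected. Then the eigenvalues of $\Omega_j$ converge to those of $\Omega$, and the normalized positive first eigenfunctions converge in $L^2$.
\end{lemma}

\begin{proof}
Each function in $C_c^\infty(\Omega)$ is supported in $\Omega_j$ for large $j$. Conversely, a weak $H^1$ limit $f$ of functions in $H_0^1(\Omega_j)$ vanishes outside $\Omega$ and has $f/\rho\in L^2(\Omega)$, by \eqref{eq:hardy} and Fatou's lemma. Hence $f\min\{1,(\rho/\epsilon-1)_+\}\to f$ in $H^1$ as $\epsilon\to0$, and $f\in H^1_0(\Omega)$. The lemma follows from the min-max principle and the simplicity of $\lambda_1$.
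\end{proof}

Call a connected domain \emph{regular} if it has a smooth defining function $F$, positive inside, with $\Hess F<0$ on $\overline\Omega$. Then $F$ has exactly one critical point, so $\Omega$ is diffeomorphic to a ball. By a theorem of Greene and Wu \cite{GW}, strictly concave functions can be approximated uniformly by smooth functions with negative definite Hessian. Apply this to $\log\rho$ and take superlevel sets. We find that \emph{every locally convex domain is exhausted by regular domains}, each of which contains every geodesic segment of $\Omega$ whose endpoints it contains. These domains inherit convexity or strong convexity, and their diameters and eigenvalues converge to those of $\Omega$.

Our small gaps will come from the following Agmon-type estimate.

\begin{lemma}\label{lem:neck}
Let $u$ be the first eigenfunction of $\Omega$, with $\int u^2=1$. Let $|\nabla\xi|\le1$ on $\Omega$, let $\alpha,\sigma>0$ with $\alpha\sigma\ge1$, and put $\chi=\max\{-1,\min\{1,\xi/\alpha\}\}$. If
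\[
\lambda_1\big(\Omega\cap\{|\xi|<2\alpha\}\big)\ge\lambda_1(\Omega)+2\sigma^2\qquad\text{and}\qquad\int\chi u^2=0,
\]
then $\Gamma(\Omega)\le\alpha^{-2}(\sinh^2(\alpha\sigma)-1)^{-1}$.
\end{lemma}

\begin{proof}
For Lipschitz $f$ we have $\int|\nabla(fu)|^2-\lambda_1(\Omega)\int f^2u^2=\int|\nabla f|^2u^2$. The choice $f=\sinh(\sigma(2\alpha-|\xi|)_+)$ gives $2\sigma^2\int f^2u^2\le\sigma^2\int(1+f^2)u^2$, so $\int f^2u^2\le1$. Therefore $\int_{\{|\xi|<\alpha\}}u^2\le\sinh^{-2}(\alpha\sigma)$. Since $\chi u$ is orthogonal to $u$, the choice $f=\chi$ gives $\Gamma\le\int|\nabla\chi|^2u^2/\int\chi^2u^2$, and the claim follows.
\end{proof}

\section{Small gaps in positive curvature}\label{sec:examples}

\subsection{Spherical caps}

Let $\mu(\psi)$ be the first Dirichlet eigenvalue of a ball of radius $\psi$ in $\Sp^m$, and set
\[
S(\psi)=\mu(\psi)^{-1/2},\qquad Q_m=\frac{SS''}{S'^2}\Big|_{\psi=\pi/2}.
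\]
For $m=1$ the function $S$ is linear, as it is for Euclidean balls. Our examples exist because $Q_m>0$ when $m\ge2$.

\begin{lemma}\label{lem:cap}
We have $Q_m>\frac13$ for $m\ge2$, and $Q_m>1$ for $m\ge5$.
\end{lemma}

\begin{proof}
Write $\mu=\nu(\nu+m-1)$ and $\nu=1+2e$, so that $e=0$ for the hemisphere. As a function of the cosine $z$ of the radius, the eigenfunction is $P(z)={}_2F_1(-\nu,\nu+m-1;\frac m2;\frac{1-z}2)$. It solves $(1-z^2)P''-mzP'+\mu P=0$. Since $P''(0)=-\mu P(0)=O(e)$, its zero is at $-P(0)/P'(0)+O(e^3)$. Let $\mathsf G$ be Euler's gamma function and $\Psi=\mathsf G'/\mathsf G$. Gauss's formula
\[
{}_2F_1\big(a,b;\tfrac{a+b+1}2;\tfrac12\big)=\sqrt\pi\,\mathsf G(\tfrac{a+b+1}2)\big/\big(\mathsf G(\tfrac{a+1}2)\mathsf G(\tfrac{b+1}2)\big)
\]
evaluates both $P(0)$ and $P'(0)$, and gives
\[
\frac\pi2-\psi=\frac{\mathsf G(-\frac12-e)\,\mathsf G(\frac m2+e)}{2\,\mathsf G(-e)\,\mathsf G(\frac{m+1}2+e)}+O(e^3)=c\,(e-Be^2)+O(e^3),
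\]
where $c>0$ and $B=2-2\log2+\Psi(\frac{m+1}2)-\Psi(\frac m2)$. As $\mu=m+2(m+1)e+4e^2$, we obtain
\[
Q_m=3-\frac{2\mu\mu''}{\mu'^2}=3-\frac{2m}{m+1}\Big(B+\frac2{m+1}\Big).
\]
Thus $Q_2=\frac{16}3\log2-\frac{29}9>0.47$, $Q_3=\frac34$ and $Q_4=\frac{32}5\log2-\frac{263}{75}>0.92$. The concavity of $\Psi$ gives $\Psi(\frac{m+1}2)-\Psi(\frac m2)\le\frac1{m-1}$. Hence $Q_m>1$ whenever $\frac1{m(m-1)}+\frac2{m+1}<2\log2-1=0.386\ldots$. For $m\ge5$ the left side is at most $\frac{23}{60}=0.383\ldots$.
\end{proof}

\subsection{Hypersurfaces of revolution}

\begin{proposition}\label{prop:rev}
Let $M_\epsilon\subset\R\times\R^n$, $n\ge3$, be complete hypersurfaces of positive curvature. Suppose that over a fixed open interval containing $x_0$ they are given by $|y|=\epsilon h_\epsilon(x)$, that $h_\epsilon\to h>0$ smoothly as $\epsilon\to0$, and that
\begin{equation}\label{eq:crit}
-hh''<Q_m\,h'^2\quad\text{at }x_0 .
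\end{equation}
Then for small $\epsilon$, $M_\epsilon$ contains a strongly convex domain with $C^{-1}\le D\le C$ and $\Gamma\le e^{-c/\epsilon}$, where $c,C>0$ do not depend on $\epsilon$.
\end{proposition}

\begin{proof}
Let $t$ be arclength along a meridian. Define $s$ by $ds=h_\epsilon^{-2}dt$, with $s=0$ at $x_0$, and regard $q_\epsilon=1/h_\epsilon$ as a function of $s$. On a fixed cylinder $[-s_0,s_0]\times\Sp^m$, with points $(s,\omega)$, the metric is
\[
q_\epsilon^{-4}ds^2+\epsilon^2q_\epsilon^{-2}g_{\Sp^m}.
\]
The functions $q_\epsilon$ converge smoothly to a function $q$ with $q_s=-h'$ and $q_{ss}=-h^2h''$. Since $h''\le0$, condition \eqref{eq:crit} says that $q_s\ne0$ and $qq_{ss}/q_s^2<Q_m$ at $s=0$.

\emph{Step 1: the domains.} Choose $\psi_0<\pi/2$ so that $(qq_{ss}/q_s^2)(0)<(SS''/S'^2)(\psi_0)$. Put
\[
\psi(s)=\psi_0+b_1s-b_2s^2,\qquad V(s)=q(s)^2\mu(\psi(s)),
\]
where $b_1$ is determined by $b_1(S'/S)(\psi_0)=(q_s/q)(0)$. Then $V'(0)=0$, and for small $b_2>0$,
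\[
\tfrac12(\log V)''(0)=\frac{q_s^2}{q^2}\Big(\frac{qq_{ss}}{q_s^2}-\frac{SS''}{S'^2}\Big)+2b_2\frac{S'}S<0 .
\]
Fix $\ell>0$, small compared with $s_0$, such that $0<\psi<\pi/2$ and $V''<0$ on $[-2\ell,2\ell]$. Let $\vartheta$ be the distance from a point of $\Sp^m$. For $|\tau|\le\ell$ define the connected domain
\[
\Omega_\tau=\big\{\vartheta<\psi(s)\big\}\cap\big\{\ell^{-2}(s-\tau)^2+\tfrac15\vartheta^2<1\big\}.
\]

\emph{Step 2: convexity.} In the product metric of $\R\times\Sp^m$, both faces of $\Omega_\tau$ are strictly convex. Indeed, the second defining function has positive Hessian where $\vartheta<\pi/2$, and
\[
\Hess(\vartheta-\psi)=\cot\vartheta\,(g_{\Sp^m}-d\vartheta^2)+2b_2\,ds^2
\]
has kernel transverse to the first face. After multiplying their velocity by $h_\epsilon^2$, the geodesics of $M_\epsilon$ become the solutions of
\begin{equation}\label{eq:geod}
\ddot s=-\epsilon^2q_\epsilon\,\partial_sq_\epsilon\,|\dot\omega|^2,\qquad\nabla_{\dot\omega}\dot\omega=0 .
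\end{equation}
These equations converge to the geodesic equations of the product. Strict convexity of a hypersurface is an open condition which depends only on unparametrized geodesics. So for small $\epsilon$ all $\Omega_\tau$ are locally convex in $M_\epsilon$, and any two points of $\Omega_\tau$ are joined by a geodesic $\gamma$ in $\Omega_\tau$. Its projection to $\Sp^m$ lies in an open hemisphere, so it is the unique shortest arc between its endpoints.

A minimizing geodesic of $M_\epsilon$ between the same points has length at most $C(\ell+\epsilon)$, so it stays in the cylinder. It also projects to the shortest arc, since otherwise it could be shortened. Parametrize both curves over $[0,1]$. Their $s$-components solve the first equation of \eqref{eq:geod} with the same constant $|\dot\omega|<\pi$ and the same boundary values. The right side has Lipschitz constant $O(\epsilon^2)$ in $s$, so the two curves agree. Thus $\Omega_\tau$ is strongly convex.

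\emph{Step 3: the gap.} Let $V_0=\max\{V(\ell/3),V(-\ell/3)\}<V(0)$. Choose $s_1>0$ so that $V_1=\min_{|s|\le s_1}V>V_0$. Estimating the Rayleigh quotient on each slice $\{s=\text{const}\}$ gives
\[
\lambda_1\big(\Omega_\tau\cap\{|s|<s_1\}\big)\ge\epsilon^{-2}(V_1+o(1)).
\]
On the other hand, $\Omega_\tau$ contains the full caps $\{\vartheta<\psi(s)\}$ for all $s$ in one of the intervals $\pm[\ell/3,2\ell/3]$. This bounds $D$ from below. Multiplying the first eigenfunctions of these caps by a fixed bump function of $s$, we also get
\[
\lambda_1(\Omega_\tau)\le\epsilon^{-2}(V_0+o(1))+C .
\]
So the first hypothesis of Lemma \ref{lem:neck} holds uniformly in $\tau$, with $\xi$ a fixed positive multiple of $s$, $\alpha$ fixed, and $\sigma=c/\epsilon$. By Lemma \ref{lem:cont}, $\int_{\Omega_\tau}\chi u^2$ is continuous in $\tau$. It is positive for $\tau=\ell$, when $\Omega_\tau\subset\{s>0\}$, and negative for $\tau=-\ell$. We apply Lemma \ref{lem:neck} at a value of $\tau$ where it vanishes.
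\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graph}]
The function $(1+|y|^2)^{p/2}$ has positive definite Hessian, so $M$ has positive curvature operator. Over $x\in(\frac12,2)$, the rescaled hypersurface $T^{-1}M$ is given by
\[
|y|=T^{1/p-1}\big(x^{2/p}-T^{-2/p}\big)^{1/2}.
\]
Let $T\to\infty$ and $\epsilon=T^{1/p-1}$. The limiting profile $h=x^{1/p}$ has $-hh''/h'^2=p-1$, which is less than $Q_m$ by Lemma \ref{lem:cap}. Apply Proposition \ref{prop:rev} and scale back by $T$.
\end{proof}

Nearly round ellipsoids in $\R^3$ are the main examples with $\Gamma_1$ in \cite{KNTW}. Long ellipsoids of higher dimension behave differently.

\begin{example}\label{ex:ellipsoid}
For $n\ge6$ and small $\epsilon$, the ellipsoid $x^2+\epsilon^{-2}|y|^2=1$ in $\R\times\R^n$ contains a strongly convex domain with $\Gamma D^2\le e^{-c/\epsilon}$.
\end{example}

Here $h=\sqrt{1-x^2}$ and $-hh''/h'^2=x^{-2}$, which is less than $Q_m$ for $x$ near $1$.

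\subsection{Metrics near the round sphere}

\begin{proof}[Proof of Theorem \ref{thm:near}]
We use metrics of the form
\[
g=dt^2+a(t)^2dx^2+f(x,t)^2g_{\Sp^{m-1}},\qquad t\in[0,\tfrac\pi2],\quad x\in\R/2\pi\mathbb Z .
\]
The round metric has $a=\cos t$ and $f=\sin t$.

\emph{Step 1: the metric.} Fix a smooth $\zeta\ge0$ supported in $[0,3)$, with $\zeta(z)=z^3$ on $[0,2]$. Let $c_0>0$ be small in terms of $\zeta$. Let $\mu_0$ be the first eigenvalue of the unit ball of $\R^m$, and put $A=(2\mu_0+1)/(m(m-1))$. For a sufficiently small $\ell>0$, which we now fix, there is a smooth even $2\pi$-periodic function $k$ with
\[
|k|,|k'|\le c_0,\qquad k''\ge-c_0,\qquad k(x)=Ax^2\ \text{ for }|x|\le\ell .
\]
(Take $k''$ to be a narrow bump minus its mean.) Next fix a large $\Lambda$, let $\epsilon\to0$, and write $\kappa=\Lambda\epsilon^2$ and $z=t/\epsilon$. Error terms may depend on $\Lambda$.

Let $\chi=\chi(z)$ be a cutoff which equals $1$ for $z\le3$ and $0$ for $z\ge4$. Solve
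\[
a''=-\kappa\chi-(1-\chi)\cos t,\qquad b''=-\Lambda t\chi-(1-\chi)\sin t,
\]
with $a(0)=b'(0)=1$ and $a'(0)=b(0)=0$. For $t\ge4\epsilon$, the differences $a-\cos t$ and $b-\sin t$ are affine, of sizes $O(\epsilon t)$ and $O(\epsilon^2t)$. We cut these differences off on $[\frac12,1]$, and set $f=b-\kappa\epsilon\,k(x)\zeta(z)$. For $z\le3$ we then have
\[
a=1-\tfrac12\kappa\epsilon^2z^2,\qquad f=\epsilon\big(z-\tfrac16\kappa z^3-\kappa k(x)\zeta(z)\big),
\]
so $g$ is smooth. From these formulas, $|\nabla^j(g-g_0)|=O(t^{1-j}\min\{t,\epsilon\})$ for $j\le2$. Hence $g\to g_0$ in $C^1$ and in $W^{2,p}$.

\emph{Step 2: curvature.} Let $\Hess_B$ be the Hessian of the base metric $dt^2+a^2dx^2$. The eigenvalues of the curvature operator are $-a''/a$, the eigenvalues of $-f^{-1}\Hess_Bf$ and, if $n\ge4$, $(1-|\nabla f|^2)/f^2$. For $t\ge\frac12$ they converge to $1$. For $3\epsilon\le t\le\frac12$ they are positive because $f=b$, $a''<0$, $b''<0$ and $a'<0<b'<1$. For $z\le3$ we have $a''<0$ and, in the basis $\partial_z,\partial_x$,
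\[
-\Hess_Bf=\kappa\epsilon z\left[\begin{pmatrix}1+k\zeta''/z&k'\zeta'/z\\k'\zeta'/z&1+k''\zeta/z\end{pmatrix}+o(1)\right],\qquad
1-|\nabla f|^2=\kappa z^2\Big(1+\frac{2k\zeta'}{z^2}+o(1)\Big).
\]
Since $c_0$ is small, the curvature operator is positive here too, up to and including $z=0$. Note that no upper bound on $k''$ was needed.

\emph{Step 3: the domain.} Let $\Omega=\{z+\kappa x^2<1\}\cap\{x^2+t^2<\ell^2\}$. The second face is strictly convex for $g_0$, since $\ell$ is small, and hence for $g$. On the first face put $F=z+\kappa x^2$. The Hessian of $F$ in the directions of $\Sp^{m-1}$ is $\langle\nabla F,\nabla f\rangle/f>0$. In the remaining principal direction $X=\partial_x-2\kappa x\partial_z$ it is
\[
\Hess F(X,X)=aa'/\epsilon+\kappa(2+o(1))=\kappa(1+o(1))>0 .
\]
So $\Omega$ is locally convex.

A minimizing geodesic of $(\Sp^n,g)$ between two points of $\Omega$ has length less than $3\ell$. Along it, $t''\ge-2t$ in the sense of distributions, because $\Hess t\ge(a'/a)g$ for $0<t\le\frac12$. It therefore stays in the solid cylinder $\{|x|\le5\ell,\ z\le2\}$. In the coordinates $(x,z\omega)\in\R\times\R^m$, $\omega\in\Sp^{m-1}$, the metric there is block diagonal and equals $(1+O(\epsilon^4))dx^2+\epsilon^2(g_{\R^m}+O(\epsilon^2))$, with errors measured in $C^2$. Its Christoffel symbols tend to zero in $C^1$. Consequently, geodesics $[0,1]\to\{|x|\le5\ell,\ z\le2\}$ are almost straight and have bounded coordinate speed. Two of them with the same endpoints satisfy $|(\gamma_1-\gamma_2)''|\le o(1)\|\gamma_1-\gamma_2\|_{C^1}$, and so coincide. It follows that $\Omega$ is strongly convex.

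\emph{Step 4: the gap.} After scaling by $\epsilon^{-1}$, the slice of $\{F<1\}$ at $x$ is a ball of radius $1-\kappa x^2$. The volume form of $g$ gives it the radial density $z^{m-1}e^{-\beta z^2}(1+O(\epsilon^4))$, where $\beta=(m-1)\kappa(\frac16+k(x))$. Conjugation by $e^{\beta z^2/2}$ replaces the weight $e^{-\beta z^2}$ by the potential $\beta^2z^2-m\beta$. So for $|x|\le\ell$ the first eigenvalue of the slice is
\[
\epsilon^{-2}\big(\mu_0(1+2\kappa x^2)-m\beta+O(\epsilon^4)\big)=E_\epsilon-\Lambda x^2+o(1),
\]
by the choice of $A$, where $E_\epsilon$ does not depend on $x$. We argue as in Proposition \ref{prop:rev}, with a test function supported in $\ell/2\le x\le3\ell/4$. This gives
\[
\lambda_1\big(\Omega\cap\{|x|<\tfrac\ell4\}\big)\ge E_\epsilon-\frac{\Lambda\ell^2}{16}+o(1),\qquad
\lambda_1(\Omega)\le E_\epsilon-\frac{\Lambda\ell^2}4+\frac{16\pi^2}{\ell^2}+o(1).
\]
The first eigenfunction is even in $x$. For large $\Lambda$ and small $\epsilon$, Lemma \ref{lem:neck} thus applies with $\xi=x/2$, $\alpha=\ell/16$ and $\sigma=\ell\sqrt\Lambda/4$. We obtain $\Gamma D^2\le Ce^{-c\sqrt\Lambda}$, with $c,C$ independent of $\Lambda$ and $\epsilon$. Choosing first $\Lambda$ and then $\epsilon$ proves the theorem.
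\end{proof}

\section{The sharp estimate via an unbounded barrier}\label{sec:barrier}

In this section $M^n$ is closed and simply connected, $n\ge2$, and $\Omega\subset M$ is a regular domain. We assume that
\begin{equation}\label{eq:adm}
|\sec-1|\le\theta^2\ \text{ on }M,\qquad|\nabla\Rm|\le\theta^2/\rho\ \text{ on }\Omega,
\end{equation}
where $\theta>0$ is sufficiently small in terms of $n$. The constants $c,C>0$, and those implied by $O(\cdot)$, depend only on $n$. By the theorems of Myers and Klingenberg, $D\le4$ and the injectivity radius of $M$ is at least $3$ (see \cite{Pet}).

\begin{proposition}\label{prop:main}
\textup{(i)} If $r\le\theta^2$, then $\Gamma(\Omega)\ge3\pi^2/D^2+c$.

\textup{(ii)} If $M$ is the unit sphere, then $\Gamma(\Omega)\ge3\pi^2/D^2+cD^2$, with no restriction on $r$.
\end{proposition}

Part (ii) adds a remainder to the estimate of \cite{DSW}. We need it to keep the inequality strict for nonsmooth limits.

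\subsection{The barrier}

Let $u$ be the first eigenfunction with $\max u=1$, let $u_2$ be a second eigenfunction, and put
\[
\lambda=\lambda_1,\qquad v=\log u,\qquad w=u_2/u,\qquad L=\Delta+2\langle\nabla v,\nabla\,\cdot\,\rangle .
\]
Then $\Delta v+|\nabla v|^2=-\lambda$. The function $w$ is smooth on $\overline\Omega$ and satisfies $Lw=-\Gamma w$ \cite{SWYY}. Since $\partial\Omega$ is strictly convex, the largest eigenvalue of $\Hess v$ tends to $-\infty$ at the boundary, uniformly in compact smooth families of domains (see \cite[Lemma 3.4]{SWW} and its proof). We also have
\begin{equation}\label{eq:basic}
\frac1{4r^2}\le\lambda\le\lambda_2\le\frac C{r^2},\qquad|\nabla v|\le\frac C\rho,\qquad|\Hess v|\le\frac C{\rho^2}.
\end{equation}
The eigenvalue bounds follow from \eqref{eq:hardy} and from test functions on an inscribed ball. For the other two, rescale $B(x,\rho(x)/2)$ to unit size. Then $\Rm$, $\nabla\Rm$ and $\lambda$ are bounded, and the Harnack and Schauder estimates apply in harmonic coordinates.

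Our barrier is
\[
H=1+\log(\lambda r\rho)-2v .
\]
When we differentiate $H$ at a point, we replace $\rho$ by a smooth upper support function with $|\nabla\rho|=1$ and $\Delta\rho\le0$ there. This can only increase $H$ nearby, so it preserves each of the maxima considered below.

\begin{lemma}\label{lem:H}
We have $H\to\infty$ at $\partial\Omega$, and
\[
1\le H\le\frac{CD}\rho,\qquad|\nabla H|\le\frac C\rho,\qquad LH\le2\lambda-\frac1{2\rho^2}.
\]
\end{lemma}

\begin{proof}
Since $\Delta(r\rho-\frac12\rho^2)\le-1$ and $\Delta u\ge-\lambda$, the maximum principle gives $u\le\lambda r\rho$. Hence $H\ge1-v$. It also follows that $\rho\ge cr$ at a maximum point of $u$. By concavity, $\rho\ge c\rho(x)$ on a shortest geodesic from that point to $x$. Integrating \eqref{eq:basic} gives $|v(x)|\le CD/\rho(x)$, and with it the upper bound for $H$. The gradient bound is immediate from \eqref{eq:basic}. Finally $Lv=|\nabla v|^2-\lambda$, so
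\[
LH\le2\lambda-2|\nabla v|^2+\frac{2|\nabla v|}\rho-\frac1{\rho^2}\le2\lambda-\frac1{2\rho^2}.\qedhere
\]
\end{proof}

\subsection{A one-point estimate}

\begin{lemma}\label{lem:one}
If $r\le\theta^2$, then $\Hess v\le(\theta H-\frac12\sqrt\lambda)\,g$ and $\Gamma\ge1/(4r)$.
\end{lemma}

\begin{proof}
Let $F$ be a concave defining function of $\Omega$. The domains $\{F>t\}$, $0\le t<\max F$, are regular and satisfy the same hypotheses, because $\rho$ decreases when the domain shrinks. We prove the Hessian bound for all of them, each with its own $\lambda$, $v$ and $H$. As $t\to\max F$, they converge smoothly after rescaling to a Euclidean ellipsoid, on which $\Hess v$ is uniformly negative \cite{AC}. So for $t$ near $\max F$ we have $\Hess v\le-c_F\lambda g$ for some $c_F>0$. Since $\lambda\to\infty$, the bound holds strictly for these $t$. It is also strict near the boundary for every $t$.

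If the bound fails, then for some $t$ it holds with equality at an interior point and a unit vector $e_1$. Extend $e_1$ by radial parallel transport and let $v_{11}=\Hess v(e_1,e_1)$. Differentiating $\Delta v+|\nabla v|^2=-\lambda$ twice, as in \cite[proof of Theorem 2.1]{KNTW}, gives at this point
\[
Lv_{11}=-2v_{11}^2+2v_{11}\Ric_{11}-2\Tr\big[(\Hess v+dv\otimes dv)\circ R(\cdot,e_1)e_1\big]+O(|\nabla\Ric||\nabla v|).
\]
By \eqref{eq:adm} and \eqref{eq:basic}, the trace is $-\lambda-v_{11}-v_1^2+O(\theta^2\rho^{-2})$. Moreover $v_{11}^2\le\frac14\lambda+\theta^2H^2\le\frac14\lambda+C\theta^2\rho^{-2}$. Therefore
\[
Lv_{11}\ge2\lambda-2v_{11}^2+2nv_{11}-C\theta^2\rho^{-2}\ge\tfrac54\lambda-n^2-C\theta^2\rho^{-2}.
\]
But $v_{11}-\theta H$ has a maximum here, so $Lv_{11}\le2\theta\lambda-\frac12\theta\rho^{-2}$. Since $\lambda\ge\frac14\theta^{-4}$, this is a contradiction for small $\theta$.

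For the gap, put $\tau=\theta r$. The function $|\nabla w|e^{-\tau H}$ has a positive interior maximum. There the Bochner formula, Kato's inequality and the Hessian bound give
\[
-\Gamma+\sqrt\lambda-2\theta H\le\frac{L|\nabla w|}{|\nabla w|}\le\tau LH+\tau^2|\nabla H|^2\le2\theta r\lambda-\frac{\theta r}{4\rho^2}.
\]
As $2H\le C/\rho\le r/(4\rho^2)+C^2/r$, we conclude that $\Gamma\ge\sqrt\lambda-C\theta/r\ge1/(4r)$.
\end{proof}

If $D^2\ge24\pi^2r$, the lemma gives $\Gamma\ge3\pi^2/D^2+1/(8r)$. So two cases of Proposition \ref{prop:main} remain:
\begin{enumerate}
\item[(a)] $r\le\theta^2$ and $D^2\le24\pi^2r$;
\item[(b)] $M$ is the unit sphere.
\end{enumerate}
In case (a) we have $D\le C\theta$ and $\lambda D^4\le C$. In normal coordinates $\Omega$ lies in a cube of side $(1+O(\theta^2))D$, so $\lambda\ge\frac32\pi^2/D^2$. In case (b) we have $D<\pi$ and $\lambda\ge\pi^2/(2r)^2\ge\pi^2/D^2$ (see \cite{Ling}), and \eqref{eq:adm} holds for every $\theta>0$.

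\subsection{A two-point estimate}

In both cases the distance $d(x,y)$ is smooth on $\Omega\times\Omega$ away from the diagonal. Let $e_1,\dots,e_n$ be a parallel orthonormal frame along the geodesic from $x$ to $y$, with $e_n$ its tangent. On $M\times M$ put $E_i=(e_i,e_i)$ for $i<n$, and $E_n=(-e_n,e_n)=\nabla d$. Write
\[
s=d/2,\quad T=\tan s,\quad\bv=v(x)+v(y),\quad\cH=H(x)+H(y),\quad\rho_*=\min\{\rho(x),\rho(y)\},
\]
\[
Z=\langle\nabla\bv,\nabla d\rangle,\qquad Y=Z-mT,\qquad\cL=\sum_{i=1}^n\nabla^2_{E_i,E_i}+2\langle\nabla\bv,\nabla\,\cdot\,\rangle .
\]
The shift by $mT$ is taken from \cite{DSW}. Note that $E_ns=1$, that $E_is=0$ for $i<n$, and that $\rho\ge\rho_*$ along the geodesic. Lemma \ref{lem:H} and the concavity of $\log\rho$ give
\begin{equation}\label{eq:HH}
\cL\cH\le4\lambda-\tfrac12\rho_*^{-2},\qquad E_n\cH\le-2Z .
\end{equation}

\begin{lemma}\label{lem:Y}
In case \textup{(a)} we have $\cL s=Y+O(\theta^2s)$ and
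\[
\cL Y\ge T\big(4\lambda+m^2+Y^2+2E_nY\big)-C\theta^2\big(s\rho_*^{-2}+|Z|\big).
\]
In case \textup{(b)} the same holds without the error terms.
\end{lemma}

\begin{proof}
Let $A=\Hess d$. Since $\Delta\nabla v+2\nabla_{\nabla v}\nabla v=\Ric(\nabla v)$, the product rule gives
\begin{equation}\label{eq:LZ}
\cL Z=\langle\nabla\bv,N\rangle+2\sum_i\Hess\bv(E_i,AE_i)+2A(\nabla\bv,\nabla\bv),\qquad N=\Ric(\nabla d)+\sum_i\nabla^2_{E_i,E_i}\nabla d .
\end{equation}
On the unit sphere, $A$ has eigenvalue $-T$ on $(e_i,e_i)$ and $1/T$ on $(-e_i,e_i)$ for $i<n$, and it annihilates $(\pm e_n,e_n)$. In case (a), the Jacobi equation on an interval of length $2s$ is perturbed by $O(\theta^2)$, so $A$ differs from this model by $O(\theta^2s)$. This proves the formula for $\cL s$.

On the sphere, $N$ is a multiple of $\nabla d$ by symmetry. Since $|\nabla d|^2=2$, we have $\langle N,\nabla d\rangle=2m-\sum_i|AE_i|^2$, and so $N=m(1-T^2)\nabla d$. We claim that in case (a)
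\begin{equation}\label{eq:N}
N=\big(m(1-T^2)+O(\theta^2)\big)\nabla d+O(\theta^2s/\rho_*).
\end{equation}
The term $i=n$ in $N$ vanishes. For $i<n$, move $(x,y)$ along the geodesic with velocity $E_i$ and parameter $\tau$, and let $\gamma(\tau,t)$, $t\in[0,1]$, be the connecting geodesics. Put $X=\partial_t\gamma$, $J=\partial_\tau\gamma$ and $K=\nabla_\tau J$, and write $'$ for $\nabla_t$. At $\tau=0$ we have $|X|=d$, $|J|\le C$ and $|J'|\le Cd^2$, and $K$ vanishes at both ends. Differentiating the Jacobi equation in $\tau$ gives
\[
K''+R(K,X)X=\nabla\Rm*J*J*X*X+\Rm*J*J'*X=O(\theta^2d^2/\rho_*+d^3).
\]
As $\rho_*\le\theta^2$, it follows that $|K'|\le C\theta^2d^2/\rho_*$. Now $\nabla_\tau^2X=K'+R(J,X)J$, $\partial_\tau|X|=0$ and $\partial_\tau^2|X|=A(E_i,E_i)$. Hence at both endpoints
\[
\nabla_\tau^2\frac X{|X|}=R(e_i,e_n)e_i-\frac{A(E_i,E_i)}d\,e_n+O(\theta^2s/\rho_*).
\]
The first terms sum to $-\Ric(e_n)$, which cancels the Ricci term in $N$. Since $-A(E_i,E_i)/d=1+O(\theta^2)$ and $T^2=O(\theta^2)$, this proves \eqref{eq:N}.

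Up to errors $O(\theta^2s\rho_*^{-2})$, the second term in \eqref{eq:LZ} equals $2T(2\lambda+|\nabla\bv|^2+E_nZ)$, and the third is at least $-2T(|\nabla\bv|^2-v_n(x)^2-v_n(y)^2)$. Since $2v_n(x)^2+2v_n(y)^2\ge Z^2$, we obtain
\[
\cL Z\ge m(1-T^2)Z+T(4\lambda+Z^2+2E_nZ)-C\theta^2(s\rho_*^{-2}+|Z|).
\]
The lemma follows on substituting $Z=Y+mT$, $E_nT=1+T^2$ and $\cL T=(1+T^2)(2T+\cL s)$.
\end{proof}

We compare with a one-dimensional model in which the curvature appears as a convex potential. For $D<D'<2D$, let $\bar u_1,\bar u_2$ be the first two Dirichlet eigenfunctions of $-\partial_s^2+\beta s^2$ on $[-D'/2,D'/2]$, both positive for $0<s<D'/2$. Let $\bar\lambda$ be the first eigenvalue and $\bar\Gamma$ the gap. We take
\[
\beta=c_1\lambda\ \text{ in case (a)},\qquad\beta=c_1\ \text{ in case (b)},
\]
where $c_1=c_1(n)\le\frac1{100}$ is so small that $\beta D'^4$ is small. The functions $\phi=\bar u_1'/\bar u_1$ and $\bar w=\bar u_2/\bar u_1$ are odd and satisfy
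\[
\phi'+\phi^2=\beta s^2-\bar\lambda,\qquad\bar w''+2\phi\bar w'=-\bar\Gamma\bar w .
\]
Since $\pi^2/D'^2\le\bar\lambda\le\pi^2/D^2+\beta D^2$, we have $-\phi'\ge\phi^2+2D^{-2}$ and
\begin{equation}\label{eq:room}
\lambda-\bar\lambda-\beta\ge\tfrac16\lambda\ \text{ in case (a)},\qquad\lambda+\tfrac14m^2-\bar\lambda-\beta>0\ \text{ in case (b)}.
\end{equation}
After scaling to a fixed interval, the model is a small smooth perturbation of the one with $\beta=0$, for which $\bar w$ is a multiple of $\sin(\pi s/D')$ and $\partial_\beta\bar\Gamma=3D'^2/(8\pi^2)$. Also $\bar u_1^2\bar w'$ decreases to $0$ on $[0,D'/2]$. Therefore
\begin{equation}\label{eq:model}
\bar\Gamma\ge\frac{3\pi^2}{D'^2}+c\beta D^2,\qquad0<s\bar w'\le C\bar w,\qquad|\phi|\bar w'\le\frac{C\bar w}{D^2}\qquad(0<s\le D/2),
\end{equation}
and $|\phi|\le Cs/D^2$ for $0\le s\le D/4$.

\begin{lemma}\label{lem:two}
We have $Y\le2\phi(s)+\theta s\cH$ in case \textup{(a)}, and $Y\le2\phi(s)$ in case \textup{(b)}.
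\end{lemma}

\begin{proof}
\emph{Case} (a). Let $\Phi=Y-2\phi-\theta s\cH$. Since $\Hess v$ is bounded above, $\Phi\le s(C'-\theta\cH)$ for some $C'$ depending on $\Omega$ and $D'$. So if $\Phi$ is positive somewhere, it has a positive maximum at an interior point off the diagonal. There we write $Y=2\phi+P$, with $P>\theta s\cH\ge2\theta s$.

Integrating Lemma \ref{lem:one} along the geodesic gives $Z\le C\theta s/\rho_*$. If $s\le D/4$, then $Z\ge2\phi\ge-Cs/D^2$. If $s\ge D/4$, we use $|Z|\le C/\rho_*$. In either event $|Z|\le Cs/(D\rho_*)$. Lemma \ref{lem:Y} gives $2\phi+\frac12P\le\cL s\le Z$. Using $\phi'<0$, $\cH\le C/\rho_*$ and \eqref{eq:HH}, we find
\begin{align*}
\cL(2\phi)&=2\phi''+2\phi'\cL s\le4\beta s+\phi'P,\\
\cL(s\cH)&=s\cL\cH+\cH\cL s+2E_n\cH\le s\Big(4\lambda-\frac1{2\rho_*^2}+\frac{C\theta}{\rho_*^2}+\frac C{D\rho_*}\Big).
\end{align*}
From $E_n\Phi=0$ we get $E_nY\ge2\phi'-C\theta s/\rho_*$. Also $Y^2\ge4\phi^2+4\phi P$ and $s\le T\le2s$. Inserting all of this into Lemma \ref{lem:Y},
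\[
0\ge\cL\Phi\ge4s(\lambda-\bar\lambda-\beta)+P(4T\phi-\phi')+\theta s\Big(\frac1{2\rho_*^2}-\frac{C\theta}{\rho_*^2}-\frac C{D\rho_*}-4\lambda\Big).
\]
The middle term is nonnegative, since $-\phi'\ge\phi^2+4T^2$ for small $D$. By Young's inequality and $D^{-2}\le\lambda$, the last term is at least $-C\theta s\lambda$. For small $\theta$ this contradicts \eqref{eq:room}.

\emph{Case} (b). For $t\in[0,1]$ let $\phi_t(s)=t\phi(ts)$ and $P(t)=\sup(Y-2\phi_t)$. The function $P$ is continuous, and $P(0)\le0$ because $v$ is concave \cite{LW}. So if $P(1)>0$, then $P$ takes arbitrarily small positive values. A positive supremum is attained at an interior point off the diagonal. Indeed, $Y-2\phi_t\le C's$, and $Z\to-\infty$ when $x$ or $y$ approaches $\partial\Omega$ with $s$ bounded below. At such a point Lemma \ref{lem:Y} gives
\[
0\ge\cL Y-2\phi_t''-2\phi_t'Y\ge4T\big(\lambda+\tfrac14m^2-\bar\lambda-\beta+P(t)\phi_t\big).
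\]
The $\phi_t$ are uniformly bounded on $[0,D/2]$, so this contradicts \eqref{eq:room} when $P(t)$ is small.
\end{proof}

\subsection{The gap}

\begin{proof}[Proof of Proposition \ref{prop:main}]
We treat cases (a) and (b) together. Let $\tau=\theta D^2$ and $\Theta=\bar w(s)e^{\tau\cH}$. We use $E_n\cH\le-2Z\le-2Y$, Lemmas \ref{lem:H}, \ref{lem:Y} and \ref{lem:two}, and \eqref{eq:model}:
\begin{align*}
e^{-\tau\cH}\cL\Theta&=\bar w''+\bar w'(\cL s+2\tau E_n\cH)+\bar w\Big(\tau\cL\cH+\tau^2\sum_i(E_i\cH)^2\Big)\\
&\le\bar w''+\bar w'\big(2\phi+8\tau|\phi|+\theta s\cH+C\theta^2s\big)+\tau\bar w\big(4\lambda-\tfrac14\rho_*^{-2}\big)\\
&\le\bar w\Big(-\bar\Gamma+C\theta+C\theta\frac D{\rho_*}-\frac\theta4\frac{D^2}{\rho_*^2}+4\theta\lambda D^2\Big).
\end{align*}
Since $\lambda D^2\ge1$, this shows that $\cL\Theta\le-\Gamma_0\Theta$, where $\Gamma_0=\bar\Gamma-C\theta\lambda D^2$.

The function $W=w(y)-w(x)$ satisfies $\cL W=-\Gamma W$, and $|W|\le B\bar w(s)$ for some constant $B$. Hence $e^{-\Gamma t}W-Be^{-\Gamma_0t}\Theta$ is a subsolution of $\partial_t-\cL$ which is nonpositive at $t=0$. On bounded time intervals it is nonpositive when $x$ or $y$ is near $\partial\Omega$, and its positive part tends to zero at the diagonal. By the maximum principle it is nonpositive for all $t$. Since $W$ is positive somewhere, letting $t\to\infty$ gives $\Gamma\ge\Gamma_0$. As $D'\to D$ we obtain
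\[
\Gamma\ge\frac{3\pi^2}{D^2}+c\beta D^2-C\theta\lambda D^2 .
\]
In case (a), $\beta=c_1\lambda$ with $c_1$ independent of $\theta$, so (i) follows for small $\theta$. In case (b), let $\theta\to0$ to get (ii).
\end{proof}

\section{Deformations of metrics}\label{sec:deform}

\subsection{Smoothing by Ricci flow}

To arrange \eqref{eq:adm}, we run the Ricci flow for a time which depends on the point. Stopping almost immediately at $\partial\Omega$ will preserve convexity.

\begin{lemma}\label{lem:smooth}
There are $\eta_1,r_1,C>0$, depending only on $n$, with the following property. Let $(M,g)$ be closed and simply connected with $|\sec-1|\le\eta\le\eta_1$, and let $\sigma:M\to(0,r_1]$ be $1$-Lipschitz. Then there is a smooth metric $\tilde g$ with
\[
|\tilde g-g|\le C\eta\sigma^2,\qquad|\widetilde\nabla-\nabla|\le C\eta\sigma,\qquad|\widetilde{\sec}-1|\le C\eta,\qquad|\widetilde\nabla\widetilde{\Rm}|\le C\eta/\sigma .
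\]
\end{lemma}

\begin{proof}
Let $g_t$ solve $\partial_tg_t=-2(\Ric-mg_t)$ with initial metric $g$. Let $E$ be the difference between its curvature tensor and the tensor of constant curvature $1$. Constant curvature $1$ is stationary, so $(\partial_t-\Delta)E$ is a sum of terms linear and quadratic in $E$. The maximum principle and the Bernstein--Shi estimates \cite{Shi}, applied to $E$, give $|\nabla^kE|\le C_k\eta\,t^{-k/2}$ for $0<t\le t_0(n)$. Since $\partial_tg_t$ is a trace of $E$, integration in time yields
\[
|g_t-g|\le C\eta t,\qquad|\nabla^{g_t}-\nabla|\le C\eta\sqrt t,\qquad|(\nabla^{g_t})^k(g_{t'}-g_t)|\le C\eta\,t^{1-k/2}
\]
for $k\le3$ and $\frac1{10}\le t'/t\le10$.

Cover $M$ by balls $B(p_i,\sigma_i/10)$, $\sigma_i=\sigma(p_i)$, whose doubles have overlap at most $C$. Choose a partition of unity $\chi_i$ subordinate to the doubles, built from bump functions in the normal coordinates of $g_{\sigma_i^2}$ at $p_i$. Set $\tilde g=\sum_i\chi_i\,g_{\sigma_i^2}$. At a point $p$, with $t=\sigma(p)^2$, we have $|(\nabla^{g_t})^k\chi_i|\le C\sigma^{-k}$ for $k\le3$. Since $\tilde g-g_t=\sum_i\chi_i(g_{\sigma_i^2}-g_t)$, it follows that $|(\nabla^{g_t})^k(\tilde g-g_t)|\le C\eta\sigma^{2-k}$ at $p$ for $k\le3$. The four estimates now follow from those for $g_t$.
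\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pinch}]
By exhaustion, it suffices to find $\eta(n),c(n)>0$ such that $\Gamma\ge3\pi^2/D^2+c$ for all regular domains. These are simply connected and lift to the universal cover, so we may assume that $M$ is simply connected. Fix $\theta$ as in Proposition \ref{prop:main}, and let $r_0=\frac12\min\{\theta^2,r_1\}$.

Suppose first that $r\le r_0$. Apply Lemma \ref{lem:smooth} with $\sigma=\rho+\epsilon$. Since $\sigma=\epsilon$ on $\partial\Omega$, we can take $\epsilon\le r$ so small that $\partial\Omega$ is strictly convex for $\tilde g$. If $\eta$ is small, the regular domains exhausting $(\Omega,\tilde g)$ satisfy \eqref{eq:adm} and have inradius at most $\theta^2$. Hence $\widetilde\Gamma\ge3\pi^2/\widetilde D^2+c$. On $\Omega$ the two metrics agree up to a factor $1+O(\eta r^2)$. As $\lambda_2\le C/r^2$ and $r\le D$, both $\Gamma$ and $3\pi^2/D^2$ change by at most $C\eta$. This proves the claim for $r\le r_0$.

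If the claim fails for $r\ge r_0$, there are regular domains $\Omega_j\subset M_j$ with inradius at least $r_0$, $\eta_j\to0$, and $\limsup(\Gamma(\Omega_j)-3\pi^2/D_j^2)\le0$. By Klingenberg's estimate and Cheeger--Gromov compactness \cite{Pet}, we may assume that $M_j$ converges to the unit sphere in $C^{1,\alpha}$. We may also assume that $D_j\to D_\infty\le\pi$ and that $\rho_j\to\rho$ uniformly. The set $\Omega=\{\rho>0\}$ is nonempty and is not the whole sphere. Shortest geodesics of $\Omega_j$ subconverge to great circle arcs of length at most $D_\infty$, along which $\rho$ is concave. So $\Omega$ is convex, with diameter at most $D_\infty$. Proposition \ref{prop:main}(ii), applied to an exhaustion, gives $\Gamma(\Omega)>3\pi^2/D_\infty^2$. This contradicts Lemma \ref{lem:cont}.
\end{proof}

\subsection{Gromov--Hausdorff limits}

\begin{example}\label{ex:GH}
There is a sequence of closed manifolds satisfying $\Gamma_3$ whose Gromov--Hausdorff limit is an Alexandrov surface which does not satisfy $\Gamma_{2.51}$.
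\end{example}

\begin{proof}
For $k\ge2$ let $\zeta=e^{2\pi i/3^k}$. The map $(z_1,z_2)\mapsto(\zeta z_1,\zeta^{1+3^{k-1}}z_2)$ generates a free action on $\Sp^3$. The quotients have curvature $1$, so they satisfy $\Gamma_3$. The groups converge to $\{(a,b)\in\Sp^1\times\Sp^1:a^3=b^3\}$. Hence the quotients converge to $\Sp^2(\frac12)/\mathbb Z_3$, which has two cone points of angle $2\pi/3$. A ball of small radius $R$ about a cone point is convex and has diameter $(1+o(1))R$. Its first two radial eigenvalues are $(j_{0,i}^2+o(1))R^{-2}$, $i=1,2$, where $j_{0,i}$ are the zeros of the Bessel function $J_0$. Thus
\[
\Gamma D^2\le j_{0,2}^2-j_{0,1}^2+o(1)=24.68\ldots+o(1)<2.51\,\pi^2 .\qedhere
\]
\end{proof}

Rounding off the cone points gives a smooth surface of revolution with positive curvature and a convex domain satisfying the same inequality. So the pinching assumption in Theorem \ref{thm:pinch} cannot be dropped in dimension two either.

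\end{document}
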